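\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}

\title{The Yang-Lee Edge of the Ising Model\\ and Branched Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Parisi and Sourlas related branched polymers in $D+2$ dimensions to the Yang-Lee edge of the Ising model in $D$ dimensions. Brydges and Imbrie made this relation exact, with a repulsive gas in place of the Ising model. The edge exponent $\sigma$ of the Ising model itself was left undetermined.

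We prove Fisher's prediction that $\sigma=\frac12$ above six dimensions. The result holds at every temperature above the critical one, for sufficiently spread-out models in all $D>6$ and for the nearest-neighbor model in large $D$. In every dimension we show that the susceptibility diverges at the edge, with $\sigma\le\min(\frac12,\frac D2-1)$. The proofs rest on a cluster representation with positive weights, and a switching identity, which are valid in an imaginary field all the way to the edge. Finally, at high temperature we give an exact reduction of a branched polymer model in $D+2$ dimensions to the Ising model.
\end{abstract}

\section{Introduction and Main Results}\label{s1}

The partition function of the Ising model in a finite set $\Lambda\subset\Z^D$, in the imaginary magnetic field $ih$, is
\begin{equation}\label{Z}
Z_\Lambda(h)=2^{-|\Lambda|}\sum_{s\in\{\pm1\}^\Lambda}\exp\Big(\sum_{\{x,y\}\subset\Lambda}J_{xy}s_xs_y+ih\sum_{x\in\Lambda}s_x\Big).
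\end{equation}
We take $J_{xy}=\beta P(x-y)$, where $P$ is the uniform probability distribution on a set $\cN$. In the \emph{nearest-neighbor model} $\cN=\{|x|_1=1\}$, and in the \emph{spread-out model} $\cN=\{0<|x|_\infty\le R\}$. We assume throughout that $0<\beta<\beta_c$. This is the range in which the zero-field susceptibility is finite \cite{ABF87}.

By the Lee-Yang theorem \cite{LY52}, the zeros of $Z_\Lambda(h)$ are real, and there are $|\Lambda|$ of them in each period $\pi$. Give each zero mass $1/|\Lambda|$. As $\Lambda\nearrow\Z^D$ through cubes, these measures converge to an even measure $\rho$. The \emph{Yang-Lee edge} $h_c$ is the smallest nonnegative point of the support of $\rho$. For $|h|<h_c$ the susceptibility is
\begin{equation}\label{chi}
\chi(h)=-\frac{d^2}{dh^2}\lim_{\Lambda\nearrow\Z^D}\frac1{|\Lambda|}\log Z_\Lambda(h)=\int\frac{\rho(dk)}{(k-h)^2}.
\end{equation}
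The edge exponent $\sigma$ is defined by either of the expected power laws
\begin{equation}\label{sigma}
\rho([h_c,h_c+t])\approx t^{1+\sigma},\qquad \chi(h_c-t)\approx t^{\sigma-1}\qquad(t\searrow0).
\end{equation}

Kortman and Griffiths \cite{KG71} found this singularity in series expansions. Fisher \cite{Fis78} argued that the edge is a critical point described by $i\varphi^3$ field theory. He concluded that $\sigma$ does not depend on $\beta<\beta_c$, and that $\sigma=\frac12$ for $D>6$. Parisi and Sourlas \cite{PS81} then proposed the relation
\begin{equation}\label{PS}
\theta(D+2)=\sigma(D)+2,
\end{equation}
where $\theta$ governs the number $c_N\approx z_c^{-N}N^{-\theta}$ of branched polymers with $N$ monomers. See \cite{Car23} for a review.

Much is known about the left-hand side of (\ref{PS}). Hara and Slade proved that $\theta=\frac52$ for lattice trees above eight dimensions, provided the range or the dimension is large \cite{HS90,HS92}. Brydges and Imbrie \cite{BI03a,BI03b} proved that continuum branched polymers reduce exactly to a repulsive gas at negative activity. The further step from the gas to the Ising model rests on numerical and field-theoretic evidence \cite{LF95,PF99}. For the Ising model, Shlosman \cite{Shl86} determined the signs of the Ursell functions, Camia, Jiang and Newman \cite{CJN23} proved their monotonicity in the couplings, and Jiang and Newman \cite{JN24} identified the limit of the first zero. To our knowledge $\sigma$ has not been determined for an Ising model on $\Z^D$ with any $D\ge2$, at any finite temperature.
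\bigskip

{\bf The Edge Exponent}

We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

\begin{theorem}\label{th1}
There exist $D_0$, and $R_0(D)$ for each $D>6$, with the following property. Consider the nearest-neighbor model with $D\ge D_0$, or the spread-out model with $D>6$ and $R\ge R_0(D)$. For every $0<\beta<\beta_c$,
\begin{equation}\label{main}
\chi(h)\asymp(h_c-h)^{-1/2},\qquad \rho([h_c,h_c+t])\asymp t^{3/2}
\end{equation}
for $0\le h<h_c$ and $0<t\le1$. Thus $\sigma=\frac12$. Furthermore, with constants independent of $\beta\in[\frac12,\beta_c)$,
\begin{equation}\label{cross}
h_c\asymp(\beta_c-\beta)^{3/2},\qquad \chi(h)\asymp(\beta_c-\beta)^{-1/4}(h_c-h)^{-1/2}.
\end{equation}
\end{theorem}

The coefficient of $h^{2n}$ in the free energy is $\frac1{2n}\int k^{-2n}\rho(dk)$. By (\ref{main}) it is of order $h_c^{-2n}n^{-5/2}$, which is the counting law for branched polymers in high dimensions. Together with \cite{HS92}, Theorem~\ref{th1} verifies (\ref{PS}) above the upper critical dimension.

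The next result needs no small parameter.

\begin{theorem}\label{th2}
For either model, every $D\ge1$, every $R\ge1$ and every $0<\beta<\beta_c$, there is $c>0$ such that for small $t>0$,
\begin{align}
\chi(h_c-t)&\ge c\,t^{-1/2},\label{low1}\\
\chi(h_c-t)&\ge c\,t^{D/2-2}\,|\log t|^{-D}.\label{low2}
\end{align}
\end{theorem}

So the susceptibility always diverges at the edge, and $\sigma\le\min(\frac12,\frac D2-1)$ whenever $\sigma$ exists. The bound is attained for $D=1$, and in the setting of Theorem~\ref{th1}. For $D=2$ it gives $\sigma\le0$, where the predicted value is $-\frac16$ \cite{Car85}.
\bigskip

{\bf Dimensional Reduction}

At high temperature the step from the repulsive gas to the Ising model can be made exact in every dimension.

\begin{theorem}\label{th3}
Fix $D$ and $\cN$, and let $\beta$ be small. There exist $h_0<h_c$ and a model of self-avoiding branched polymers in $\Z^D\times\R^2$, with positive weights depending on $h\in(h_0,\frac\pi2)$, for which the following holds. The generating function $Z_{\rm BP}(h)=\sum_NZ_N(h)$ converges for $h<h_c$ and diverges for $h>h_c$. For $h_0<h<h_c$,
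\begin{equation}\label{red}
\lim_{\Lambda\nearrow\Z^D}\frac1{|\Lambda|}\log Z_\Lambda(h)=a(h)-2\pi Z_{\rm BP}(h),
\end{equation}
with $a$ analytic on $[0,\frac\pi2]$. Moreover $\sum_NN^2Z_N(h)\asymp\chi(h)$ as $h\nearrow h_c$.
\end{theorem}

Hence the polymer susceptibility exponent is $\gamma_{\rm BP}=1-\sigma$, if either exponent exists. With $\theta=3-\gamma_{\rm BP}$ this is (\ref{PS}).

We do not determine $\sigma$ for $2\le D\le6$, and we do not reach $D=7$ for the nearest-neighbor model. The estimates (\ref{main}) are up to constants and concern the integrated density of zeros.

The basic difficulty is that the weights in (\ref{Z}) are complex. In Section~\ref{s2} we show that the disagreement cluster of two copies of the model nevertheless has a positive weight, and that it obeys an exact switching identity. This leads quickly to Theorem~\ref{th2} in Section~\ref{s3}. Section~\ref{s4} proves Theorem~\ref{th1} by differential inequalities and a bootstrap, without a lace expansion. Theorem~\ref{th3} is proved in an appendix.

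\section{The Cluster Formula and the Switching Identity}\label{s2}

In this section $\Lambda$ is any finite set, the couplings $J_{xy}\ge0$ are arbitrary, and each site has its own real parameter $h_x$. Then $Z_\Lambda$ is real and even in $h$. Let $\la\cdot\ra$ be the normalized complex expectation, and put
$$
F_\Lambda=-\log\frac{Z_\Lambda(h)}{Z_\Lambda(0)},\quad m_x=\partial_xF_\Lambda,\quad G_{xy}=\partial_x\partial_yF_\Lambda,\quad G_{xyz}=\partial_x\partial_y\partial_zF_\Lambda,
$$
where $\partial_x=\partial/\partial h_x$. In terms of truncated expectations,
\begin{equation}\label{basic}
\la s_x\ra=im_x,\quad \la s_x;s_y\ra=G_{xy},\quad \la s_x;s_y;s_z\ra=-iG_{xyz},\quad G_{xx}=1+m_x^2 .
\end{equation}
Differentiating in a coupling gives
\begin{equation}\label{dJ}
\frac{\partial F_\Lambda}{\partial J_{uv}}=m_um_v-G_{uv}+G_{uv}\big|_{h=0}.
\end{equation}
A superscript $S$ refers to the model in $\Lambda\setminus S$, with the convention $m^S_x=0$ for $x\in S$. We write $d_x(S)=m_x-m^S_x$.

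Take two independent copies $s,s'$, and use the variables $p=\frac12(s+s')$, $q=\frac12(s-s')$ of Percus and Lebowitz \cite{Per75,Leb74}. At each site one of $p_x,q_x$ is zero and the other is $\pm1$. The exponent for the two copies is
$$
\sum_{\{u,v\}}2J_{uv}(p_up_v+q_uq_v)+2i\sum_uh_up_u .
$$
The field does not act on $q$, so we expand in random currents \cite{Aiz82} in this variable alone. A current $n$ assigns an integer $n_{uv}\ge0$ to each bond, and $\partial n$ is the set of sites of odd degree. For $S\ni x,y$ define
\begin{equation}\label{W}
W_{xy}(S)=2^{1-|S|}\sum_n\prod_{\{u,v\}\subset S}\frac{(2J_{uv})^{n_{uv}}}{n_{uv}!}\ \Big(\frac{Z_{\Lambda\setminus S}(h)}{Z_\Lambda(h)}\Big)^2 .
\end{equation}
The sum is over currents on $S$ with $\partial n=\{x\}\triangle\{y\}$ whose nonzero bonds connect $S$. Clearly $W_{xy}(S)\ge0$. We regard $W_{xy}$ as a measure on sets $S$.

\begin{theorem}[Cluster Formula]\label{cluster}
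Suppose that the partition functions of all subsets of $\Lambda$ are nonzero. For any function $f$ of $p$,
\begin{equation}\label{cf}
2\la q_xq_yf(p)\ra=\sum_SW_{xy}(S)\,\la f(p)\ra^S,
\end{equation}
where in $\la\cdot\ra^S$ we take two copies of the model in $\Lambda\setminus S$ and set $p=0$ on $S$.
\end{theorem}

\emph{Proof.} Expand each $e^{2J_{uv}q_uq_v}$ in a power series. The sum over the signs of the $q_u$ forces $\partial n=\{x\}\triangle\{y\}$. Let $S$ be the cluster of $x$ in $n$; it contains $y$. Every $u\in S$ carries a positive even power of $q_u$. Hence $p_u=0$, and the average over $s_u,s'_u$ gives $\frac12$. The bonds leaving $S$ carry no current, and they carry no $p$-interaction because $p=0$ on $S$. Resumming the currents outside $S$ therefore gives two independent copies of the model in $\Lambda\setminus S$. \qed
\medskip

Taking $f=1$ and then differentiating (\ref{W}), we find
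\begin{equation}\label{G23}
G_{xy}=\sum_SW_{xy}(S),\qquad G_{xyz}=2\sum_SW_{xy}(S)\,d_z(S).
\end{equation}
Next, $\partial m_x/\partial J_{uv}=-i\la s_us_v;s_x\ra=-2i\la q_x(p_uq_v+q_up_v)\ra$, so that
\begin{equation}\label{dJm}
\frac{\partial m_x}{\partial J_{uv}}=\sum_SW_{xv}(S)\,m^S_u+\sum_SW_{xu}(S)\,m^S_v .
\end{equation}
These formulas give a short proof of the theorems of \cite{Shl86,CJN23}, which we shall need.

\begin{lemma}\label{pos}
All Taylor coefficients at $h=0$ of $F_\Lambda$ and of $\partial F_\Lambda/\partial J_{uv}$ are nonnegative.
\end{lemma}

\emph{Proof.} The coefficients of degree at most one vanish. Suppose the claim holds up to degree $n$, for all $\Lambda$ and $J$. Turning off the bonds that meet $S$ reduces $F_\Lambda$ to $F_{\Lambda\setminus S}-\sum_{a\in S}\log\cos h_a$. So $F_\Lambda-F_{\Lambda\setminus S}$ has nonnegative coefficients up to degree $n$. The same then holds for $W_{xy}(S)$, which is a nonnegative multiple of $e^{2(F_\Lambda-F_{\Lambda\setminus S})}$. Now (\ref{G23}) gives the claim for $F_\Lambda$ up to degree $n+2$, and (\ref{dJm}) then gives it for $\partial F_\Lambda/\partial J_{uv}$ up to degree $n+1$. \qed
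\medskip

From now on all quantities are evaluated at a constant field $0\le h<h_\Lambda$, where $h_\Lambda$ is the first positive zero of $Z_\Lambda$. By the Lee-Yang theorem and Lemma~\ref{pos}, the Taylor series converges absolutely there. Hence $h_\Lambda$ decreases as $J$ or $\Lambda$ increases. Moreover, \emph{all field derivatives of $F_\Lambda$ are nonnegative and increase with $h$, $J$ and $\Lambda$}. We use this monotonicity freely. In particular $d_x(S)\ge0$ and $m_x\ge\tan h$.

\begin{theorem}[Switching Identity]\label{switch}
For all $x,y,a$,
\begin{equation}\label{sw}
G_{xa}G_{ay}=\sum_SW_{xy}(S)\big[\one_{a\in S}+d_a(S)^2\big].
\end{equation}
Moreover, for $a\ne b$,
\begin{align}
(1+m_a^2)\,W_{xy}(a\in S)&\le G_{xa}G_{ay},\label{one}\\
(1+m_a^2)(1+m_b^2)\,W_{xy}(a,b\in S)&\le4G_{ab}(G_{xa}+G_{xb})(G_{ya}+G_{yb}).\label{two}
\end{align}
\end{theorem}

At $h=0$, (\ref{sw}) is the familiar consequence of the switching lemma \cite{Aiz82}, and (\ref{two}) has a counterpart in \cite{ADC21}.
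\medskip

\emph{Proof.} Let $\phi(s)=\prod_{a\in A}(s_a-i\alpha_a)$ with real $\alpha_a$, and $f=(-1)^{|A|}\phi(s)\phi(s')$. This is a function of $p$, and the factor at $a$ equals $1+\alpha_a^2$ when $p_a=0$. By spin flip and complex conjugation, the expectation of a product of $k$ factors $s_a-i\alpha_a$ is $i^k$ times a real number. If the $\alpha_a$ are chosen so that $\la\phi\ra=0$, then (\ref{cf}) becomes
\begin{multline}\label{gen}
(-1)^{|A|+1}\la s_x\phi\ra\la s_y\phi\ra\\
=\sum_SW_{xy}(S)\prod_{a\in A\cap S}(1+\alpha_a^2)\ \Big|\Big\la\prod_{a\in A\setminus S}(s_a-i\alpha_a)\Big\ra^S\Big|^2 .
\end{multline}
With $A=\{a\}$ and $\alpha_a=m_a$ this is (\ref{sw}). Since $d_a(S)=m_a$ for $a\in S$, (\ref{one}) follows.

For $A=\{a,b\}$ take $\alpha_a=m_a+r$ and $\alpha_b=m_b+r$, with $r=G_{ab}^{1/2}$. By (\ref{basic}), $\la\phi\ra=0$ and
$$
\la s_x\phi\ra=-i\big[G_{abx}+r(G_{xa}+G_{xb})\big].
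$$
By (\ref{G23}), (\ref{sw}) and the Schwarz inequality,
$$
G_{abx}\le2(G_{ab}G_{xa}G_{xb})^{1/2}\le r(G_{xa}+G_{xb}).
$$
Keeping only the terms of (\ref{gen}) with $a,b\in S$, we obtain (\ref{two}). \qed
\medskip

We also need a one-step inequality. For $x\ne y$, each current in (\ref{W}) has $\sum_bn_{xb}\ge1$. Inserting $n_{xb}$ in the expansion amounts to inserting $2J_{xb}q_xq_b$ in the expectation. Hence $G_{xy}\le\sum_bJ_{xb}\,2\la q_bq_y\,2q_x^2\ra$. Apply (\ref{cf}) with $f=2q_x^2=1-s_xs'_x$. Here $\la f\ra^S$ equals $2$ if $x\in S$ and $1+(m_x^S)^2$ otherwise. Therefore
\begin{equation}\label{step}
G_{xy}\le2(1+m_x^2)\sum_bJ_{xb}G_{by}\qquad(x\ne y).
\end{equation}

\section{Divergence of the Susceptibility in Any Dimension}\label{s3}

We return to $J_{xy}=\beta P(x-y)$, and put $h_*=\inf_\Lambda h_\Lambda\le h_c$. Factoring $Z_\Lambda$ over its zeros gives
\begin{equation}\label{zeros}
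\sum_{x,y\in\Lambda}G_{xy}=\sum_{k:\,Z_\Lambda(k)=0}(k-h)^{-2}.
\end{equation}
For $h<h_*$ it follows by monotonicity that $m_x$ and $G_{xy}$ increase, as $\Lambda\nearrow\Z^D$, to translation invariant limits $m$ and $G(x-y)$. These satisfy $\sum_xG(x)=\chi=\partial_hm$.
\medskip

\emph{Proof of Theorem~\ref{th2} (\ref{low1}).} We derive the inequality $\partial_h\chi\le{\rm const}\,\chi^3$, known for lattice trees \cite{BFG86,TH87}. Work in finite volume, and let $\chi_*=\max_x\sum_yG_{xy}\ge1$ and $\omega=\tanh(\beta/|\cN|)$.

Let $a,b$ be neighbors, and let primes refer to the model without the bond $ab$. Then $(m_a,m_b)$ is a positive multiple of $(m'_a+\omega m'_b,\,m'_b+\omega m'_a)$. Hence $m_b\le m_a/\omega$. By (\ref{dJm}),
\begin{equation}\label{dJup}
\partial m_z/\partial J_{ab}\le m_aG_{bz}+m_bG_{az}.
\end{equation}
Now turn off the bonds meeting $S$, and then remove the isolated spins of $S$. This gives
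$$
\sum_zd_z(S)\le K\chi_*\sum_{a\in S}m_a,\qquad K=1+\beta+\beta/\omega .
$$
By (\ref{G23}) and (\ref{one}),
$$
\partial_h\sum_yG_{xy}\le K\chi_*\sum_{a,y}\frac{2m_a}{1+m_a^2}\,G_{xa}G_{ay}\le K\chi_*^3 .
$$
By (\ref{zeros}), $\chi_*\to\infty$ as $h\nearrow h_\Lambda$. Integration gives $\chi_*(h)^{-2}\le2K(h_\Lambda-h)$. At $h=0$ this shows that
\begin{equation}\label{gap}
h_*\ge(2K)^{-1}\chi(0)^{-2}>0,
\end{equation}
where $\chi(0)$ is the zero-field susceptibility. Since $\chi\ge\chi_*$, we also obtain $\chi(h)^{-2}\le2K(h_*-h)$ for $0\le h<h_*$. Thus $\chi$ diverges at $h_*$, so $h_*=h_c$, and (\ref{low1}) holds for all $0<t\le h_c$. \qed
\medskip

\emph{Proof of Theorem~\ref{th2} (\ref{low2}).} Let $\Lambda_n=[-n,n]^D$ and $h_n=h_{\Lambda_n}$, and set $R=1$ in the nearest-neighbor case. We estimate the rate at which $h_n\searrow h_c$.

Replace $ih$ by a complex field $H$ and put $z=e^{-2H}$. The Lee-Yang theorem for site-dependent fields implies that ${\rm Re}\,\la s_x\ra>0$ for $|z|<1$. So
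$$
\la s_x\ra=\int\frac{\zeta+z}{\zeta-z}\,\mu_x^\Lambda(d\zeta)
$$
for a probability measure $\mu^\Lambda_x$ on the unit circle, and $\sum_x\mu_x^\Lambda$ is the counting measure of the zeros. By the Mayer expansion for the gas of minus spins, the coefficient of $z^j$ depends only on the part of $\Lambda$ within distance $jR$ of $x$. Hence $\mu_x^{\Lambda_{2n}}$ has the same Fourier coefficients, up to order $n/R$, as the measure for $\Lambda_{2n}\cap(x+\Lambda_n)$. By monotonicity the latter measure is supported in $\{{\rm Re}\,\zeta\le\cos2h_n\}$.

Let $\ell$ be the increasing affine map of $[-1,\cos2h_n]$ onto $[-1,1]$, and let $T_k$ be the Chebyshev polynomial of degree $k=\lfloor n/2R\rfloor$. Then
$$
\int T_k(\ell({\rm Re}\,\zeta))^2\,\mu_x^{\Lambda_{2n}}(d\zeta)\le1 .
$$
Summing over $x$ and keeping only the first zero gives $T_k(\ell(\cos2h_{2n}))^2\le|\Lambda_{2n}|$. Since $0<h_c\le h_{2n}\le h_n\le h_1<\frac\pi2$, we have $\ell(\cos2h_{2n})\ge1+c(h_n-h_{2n})$. From $T_k(\cosh u)=\cosh ku$ we get $h_n-h_{2n}\le C(n^{-1}\log n)^2$ for large $n$. Summing over dyadic multiples of $n$,
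$$
h_n-h_c\le C(n^{-1}\log n)^2 .
$$
By monotonicity and (\ref{zeros}), $\chi(h)\ge|\Lambda_n|^{-1}(h_n-h)^{-2}$. Take $n=\lceil t^{-1/2}|\log t|\,\rceil$. \qed

\section{The Edge Singularity Above Six Dimensions}\label{s4}

We work in infinite volume, with $0\le h<h_c$. The formulas of Section~\ref{s2} remain valid, with sums over finite $S$. Indeed, $Z_{\Lambda\setminus S}/Z_\Lambda$ converges, because its logarithm is, up to a constant, an integral of the $\la s_us_v\ra$ over the couplings of the bonds meeting $S$. Also (\ref{one}) and (\ref{two}) bound the first two moments of $|S|$ uniformly in $\Lambda$, which justifies passing to the limit in the sums. Inequalities for $\beta$-derivatives are understood in integrated form.

Here $C,c$ denote absolute constants, $*$ is convolution on $\Z^D$, $\delta$ is the unit mass at $0$, and $\|\cdot\|_r$ is the $\ell^r$ norm. Put
$$
g=1+m^2,\qquad \Gamma=G/g,\qquad \Psi=(\delta+P)*\Gamma,\qquad \Phi=\Psi*\Psi .
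$$
Write $\Gamma^\circ=\Gamma-\delta$, and define $\Psi^\circ,\Phi^\circ$ in the same way. The bootstrap hypothesis, for a small $\eps>0$, is
\begin{equation}\label{H}
\beta g\le6,\qquad\|\Gamma^\circ\|_{3/2}\le\eps,\qquad\|P\|_{3/2}\le\eps .
\end{equation}
By Young's inequality it implies
\begin{equation}\label{norms}
\|\Psi^\circ\|_{3/2}\le3\eps,\qquad\|\Phi^\circ\|_3\le15\eps .
\end{equation}
Note also that $P*\Gamma\le\Psi^\circ$, that $P*\Gamma*\Gamma\le\Phi^\circ$, and that $\Psi^\circ*\Psi^\circ\le\Phi^\circ$.
\bigskip

{\bf Differential Inequalities}

The point of the next result is that a pointwise upper bound is nearly saturated after summation.

\begin{proposition}\label{diff}
Assume (\ref{H}), with $\eps$ smaller than an absolute constant.

{\rm(a)} If $h=0$, then $\partial_\beta G\le P*G*G$ and $\partial_\beta\chi\ge(1-C\eps)\chi^2$.

{\rm(b)} If $h>0$, then $\partial_hG\le V\,G*G$ and $\partial_h\chi\ge(1-C\eps)V\chi^2$, where
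\begin{equation}\label{V}
c\,\beta m\chi/g\le V\le2m(1+2\beta\chi)/g .
\end{equation}

{\rm(c)} If $h>0$, then $\beta g\le5$.
\end{proposition}

Part (a) is of the type found in \cite{Leb74,AG83}.
\medskip

\emph{Proof. Step 1: upper bounds.} Differentiating (\ref{dJm}) in $h_y$ at $h=0$ gives
\begin{equation}\label{dbeta}
\partial_\beta G_{0y}=\sum_{u,v}P(u-v)\sum_SW_{0v}(S)\,G^S_{uy}\le(P*G*G)(y).
\end{equation}

Now let $h>0$. For inhomogeneous couplings write $\chi_b=\sum_yG_{by}$. Delete the sites of $S$ one at a time. To delete $a$, multiply its remaining couplings by $r$, decrease $r$ from $1$ to $0$, and then remove the isolated spin. By (\ref{dJ}), $\sum_zd_z(S)=\sum_{a\in S}\kappa_a$, where
\begin{equation}\label{kappa}
\kappa_a=\tan h+\int_0^1dr\sum_bJ_{ab}\big(m_a\chi_b+m_b\chi_a-\partial_hG_{ab}\big).
\end{equation}
The integrand refers to the partly deleted system, and $b$ runs over the sites still present. Let a superscript $(r)$ refer to the full lattice with only the couplings at $0$ multiplied by $r$. By monotonicity and translation invariance,
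\begin{equation}\label{kappabar}
\kappa_a\le\kappa:=\tan h+\int_0^1dr\sum_bJ_{0b}\big(m^{(r)}_0\chi^{(r)}_b+m^{(r)}_b\chi^{(r)}_0\big)\le m(1+2\beta\chi).
\end{equation}
Put $V=2\kappa/g$. Then (\ref{G23}) and (\ref{one}) give $\partial_hG\le V\,G*G$.
\smallskip

\emph{Step 2: the effect of a local change.} Start from any couplings not exceeding $J$, and lower those meeting a finite set $A$ by at most $\lambda J$, where $\lambda\le1$. We claim that $m_b$ and $\chi_b$ decrease by at most
\begin{equation}\label{stab}
C\lambda\,m\sum_{a\in A}\Psi(a-b)\qquad\mbox{and}\qquad C\lambda\,\chi\sum_{a\in A}\Phi(a-b),
\end{equation}
respectively. The first bound follows from (\ref{dJup}) and $\beta g\le6$. For the second, (\ref{dJ}) and monotonicity give
$$
\partial\chi_b/\partial J_{uv}\le\chi\,(G_{ub}+G_{vb})+m\,\partial_h(G_{ub}+G_{vb}),
$$
where the right-hand side refers to the full lattice. By Step 1 and $g\le\chi$,
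$$
\beta m\,\partial_hG\le2\beta m^2g(1+2\beta\chi)\,\Gamma*\Gamma\le C\chi\,\Gamma*\Gamma .
$$
Summing over the bonds meeting $A$ proves the claim. With $\lambda=1$, (\ref{stab}) also covers the deletion of $A$, since $\Psi(0),\Phi(0)\ge1$.

In particular, $m_0^{(r)}\ge m/2$ and $\chi_b^{(r)}\ge\chi/2$ for $r\ge1-c$. Hence $\kappa\ge c\beta m\chi$, which completes (\ref{V}).
\smallskip

\emph{Step 3: lower bounds.} At $h=0$ we have $g=1$. By (\ref{dbeta}), (\ref{stab}) and (\ref{one}),
\begin{align*}
\chi^2-\partial_\beta\chi&\le C\chi\sum_{u,v,a}P(u-v)\,G_{0a}G_{av}\,\Phi(a-u)\\
&=C\chi^2\,(P*\Gamma*\Phi)(0)\le C\eps\chi^2,
\end{align*}
where we used (\ref{norms}) and H\"older's inequality. This proves (a).

Let $h>0$ and compare (\ref{kappa}) with (\ref{kappabar}). The term $\partial_hG_{ab}$ contributes at most
$$
\beta V(P*G*G)(0)=2\kappa\beta g\,(P*\Gamma*\Gamma)(0)\le C\eps\kappa .
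$$
By (\ref{stab}), a previously deleted site $a'$ lowers the other terms by at most $C\beta m\chi\,(\Phi+P*\Phi)(a-a')$. This includes the loss of the term $b=a'$. For $x\ne0$ we have $(\Phi+P*\Phi)(x)\le\Phi_1(x)$, where $\Phi_1=\Phi^\circ+P+P*\Phi^\circ$ satisfies $\|\Phi_1\|_3\le C\eps$. Since $\kappa\ge c\beta m\chi$, we conclude that
\begin{equation}\label{kl}
\sum_zd_z(S)\ge\kappa\big[(1-C\eps)|S|-C\,Q(S)\big],\qquad Q(S)=\sum_{a\ne b\in S}\Phi_1(a-b).
\end{equation}
Let $E[\cdot]$ denote summation against $\sum_yW_{0y}(S)$. By (\ref{two}) and H\"older's inequality,
\begin{equation}\label{EQ}
E[Q]\le\frac{16\chi^2}g\sum_x\Gamma^\circ(x)\Phi_1(x)\le C\eps^2\,\frac{\chi^2}g .
\end{equation}
It remains to bound $E[|S|]$ from below. Summing (\ref{sw}) over $a$ and $y$,
\begin{equation}\label{ES}
\chi^2=g\,E[|S|]+E\Big[\sum_{a\notin S}d_a(S)^2\Big].
\end{equation}
For $a\notin S$, (\ref{stab}) gives $d_a(S)\le Cm\sum_{b\in S}\Psi^\circ(a-b)$. Therefore
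$$
\sum_{a\notin S}d_a(S)^2\le Cm^2\sum_{b,b'\in S}\Phi^\circ(b-b')\le Cg\big(\eps|S|+Q(S)\big).
$$
With (\ref{EQ}) and (\ref{ES}) this yields $g\,E[|S|]\ge(1-C\eps)\chi^2$. Finally, by (\ref{G23}), (\ref{kl}) and (\ref{EQ}),
$$
\partial_h\chi=2E\Big[\sum_zd_z(S)\Big]\ge(1-C\eps)\,\frac{2\kappa}g\,\chi^2 .
$$
This proves (b).
\smallskip

\emph{Step 4: proof of (c).} From (\ref{dJ}) and $G_{00b}=2m_0G_{0b}$ we have $\partial m_0/\partial J_{0b}=(1+m_0^2)m_b-m_0G_{0b}$. Hence
$$
\arctan m-h=\int_0^1dr\sum_bJ_{0b}\bigg(m_b^{(r)}-\frac{m_0^{(r)}G^{(r)}_{0b}}{1+(m_0^{(r)})^2}\bigg).
$$
The right-hand side never exceeds $\beta m$. Under (\ref{H}) it is at least $(1-C\eps)\beta m$. Indeed, for $b\ne0$, (\ref{stab}) gives $m_b^{(r)}\ge(1-C\eps)m$, and (\ref{step}) bounds the fraction by $2m\beta g\,(P*\Gamma)(b)\le C\eps m$. Subtract the upper bound taken at the field $h'<h$ where the magnetization is $m/2$. We get
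$$
\big(\tfrac12-C\eps\big)\beta m\le\arctan m-\arctan\frac m2\le\frac{m/2}{1+m^2/4}\le\frac{2m}g ,
$$
and so $\beta g\le5$. \qed
\bigskip

{\bf Spreading of Convolution Powers}

Proposition~\ref{diff} will bound $G$ by convolution powers of $G$ at a smaller field. Such a comparison with an effective random walk is also central to the method of \cite{DP25,DMPS26}. Here we need only control one $\ell^r$ norm of the convolution powers, and two general inequalities suffice. The first is a lattice version of a R\'enyi entropy power inequality, as in \cite{BC15}.

\begin{lemma}\label{epi}
For the spread-out model, any probability distribution $\mu$ on $\Z^D$, and any $k\ge1$,
$$
\|P*\mu^{*k}\|_{6/5}\le C_D\min(k,R)^{-D/12}\,\|\mu\|_{6/5}.
$$
\end{lemma}

\emph{Proof.} The left-hand side decreases in $k$, so let $k\le R$. Let $f$ be the function on $\R^D$ equal to $\mu(x)$ on the unit cube centered at $x$. Choose $r$ with conjugate exponent $r'=6k$. The sharp Young inequality \cite{Bec75} states that
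$$
\|f^{*k}\|_{6/5}\le(A_r^k/A_{6/5})^D\,\|f\|_r^k,\qquad A_r^2=r^{1/r}(r')^{-1/r'}.
$$
Since $\log r\le r-1$, we have $A_r^{2k}\le(e/6k)^{1/6}$. H\"older's inequality gives $\|f\|_r^k\le\|f\|_1^{k-1}\|f\|_{6/5}$. Thus $\|f^{*k}\|_{6/5}\le C_Dk^{-D/12}\|\mu\|_{6/5}$.

The function $f^{*k}$ is $\mu^{*k}$ convolved with a probability density supported in $[-\frac k2,\frac k2]^D$. Let $U$ be the indicator of $[-3R,3R]^D$. Then $(P*\mu^{*k})(x)\le|\cN|^{-1}(U*f^{*k})(y)$ for all $y$ in the unit cube centered at $x$. Since $\|U\|_1\le3^D|\cN|$, the lemma follows. \qed

\begin{lemma}\label{bsg}
For each $\eta>0$ there is $\eta'>0$ with the following property. Let $\mu$ be a probability distribution on $\Z^D$, invariant under permutations and sign changes of the coordinates. If $\mu(0)\le\eta'$ and $D\ge1/\eta'$, then $\|\mu*\mu\|_{6/5}\le\eta\,\|\mu\|_{6/5}$.
\end{lemma}

\emph{Proof.} For a finite nonempty set $A$ let $e(A)=|A|^{-3}\|\one_A*\one_A\|_2^2\le1$. We use two standard facts \cite{TV06}. The Balog-Szemer\'edi-Gowers theorem says that if $e(A)\ge c_1$, then some $A'\subset A$ has $|A'|\ge c_2|A|$ and $|A'+A'|\le|A'|/c_2$, with $c_2>0$ depending only on $c_1$. Freiman's lemma says that if $A'$ has affine dimension $d$, then
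$$
|A'+A'|\ge(d+1)|A'|-\tfrac12d(d+1)\ge\tfrac12(d+2)|A'| .
$$

Interpolation between $\ell^1$ and $\ell^2$, and the Schwarz inequality for Fourier transforms, give
$$
\|\one_A*\one_B\|_{6/5}\le(|A||B|)^{11/12}\big(e(A)e(B)\big)^{1/12}.
$$
Let $A_j=\{2^{-j}<\mu\le2^{1-j}\}$ and $a_j=2^{-j}|A_j|$. Define $j_0\in\R$ by $\|\mu\|_{6/5}=2^{-j_0/6}$. Then $a_j\le\min(1,2^{(j-j_0)/5})$, and
$$
\Big(\frac{\|\mu*\mu\|_{6/5}}{\|\mu\|_{6/5}}\Big)^{1/2}\le2\sum_j2^{-(j-j_0)/12}\,a_j^{11/12}\,e(A_j)^{1/12}.
$$
The $j$th term of the sum is at most $2^{-|j-j_0|/12}$. If the conclusion fails, there is therefore a $j$ with $a_j\ge c_1$ and $e(A_j)\ge c_1$, where $c_1>0$ depends only on $\eta$. By the two facts above, some linear subspace $X\subset\R^D$ has $\dim X\le2/c_2$ and $\mu(X)\ge c_1c_2$.

The symmetry group acts irreducibly on $\R^D$. So the squared length of the projection onto $X$, averaged over the orbit of $x$, is $|x|^2\dim X/D$. Hence at most a fraction $\dim X/D$ of any nonzero orbit lies in $X$. This gives $c_1c_2\le\mu(0)+2/(c_2D)$, which is false for small $\eta'$. \qed
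\bigskip

{\bf The Bootstrap}

\begin{proposition}\label{boot}
For suitable $D_0$ and $R_0(D)$, and an $\eps$ independent of $\beta$ and small enough for Proposition~\ref{diff}, (\ref{H}) holds for all $\beta<\beta_c$ and $0\le h<h_c$.
\end{proposition}

\emph{Proof.} Move from $(0,0)$ to $(\beta,0)$ and then to $(\beta,h)$ along straight segments, with arc length $\tau$. Along this path $G$ is increasing. It is also continuous in $\ell^1$, by the upper bounds in Step~1 above, which did not use (\ref{H}). Initially $\beta=0$ and $\Gamma=\delta$. It is therefore enough to show that if (\ref{H}) holds up to $\tau$, then at $\tau$
\begin{equation}\label{improve}
\beta g\le5,\qquad\|\Gamma^\circ\|_{3/2}\le\eps/2 .
\end{equation}
We choose constants in the following order: first a ratio $L\ge8$, then $\eps$ with $C\eps\le1/2L$ in Proposition~\ref{diff}, then a large $M$, and finally $R$ or $D$. The last choice makes $\|P\|_{3/2}\le\|P\|_{6/5}=|\cN|^{-1/6}$ as small as we wish.

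On the first segment, integrating Proposition~\ref{diff}(a) gives $(1-C\eps)\beta\le1$. On the second, Proposition~\ref{diff}(c) applies. This proves the first part of (\ref{improve}).

By (\ref{step}),
\begin{equation}\label{step2}
\Gamma^\circ\le2\beta g\,P*\Gamma\le12\,P*\Gamma .
\end{equation}
As long as $\chi/g\le M$, this gives $\|\Gamma^\circ\|_{3/2}\le\|\Gamma^\circ\|_{6/5}\le12M\|P\|_{6/5}\le\eps/4$. So suppose that $\chi/g$ first reaches $M$ at some $\tau_0\le\tau$. Summing (\ref{step2}) shows that $\beta g\ge\frac14$ at $\tau_0$. Hence $g$ grows by a factor of at most $24$ on $[\tau_0,\tau]$. On this interval put $\bar G=G/g(\tau_0)$, so that
\begin{equation}\label{step3}
\Gamma\le\bar G,\qquad\bar G(0)\le24,\qquad\bar G\le24\,\delta+12\,P*\bar G .
\end{equation}
Let $\tau_n$ be the time at which $\|\bar G\|_1$ equals $Y_n=L^nM$. Let $\bar G_n$ be the value of $\bar G$ at that time, and $\mu_n=\bar G_n/Y_n$. Only times up to $\tau$ are considered.

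On both segments, Proposition~\ref{diff} has the form
$$
\partial_\tau G\le v_\tau*G*G,\qquad-\partial_\tau\chi^{-1}\ge\lambda\,\|v_\tau\|_1,\qquad\lambda=1-\frac1{2L},
$$
with $v_\tau=P$ or $v_\tau=V\delta$. For $\tau'\in[\tau_n,\tau_{n+1}]$ let $\nu=\int_{\tau_n}^{\tau'}v_u\,du$. The second inequality gives
$$
\|\nu\|_1\,\chi(\tau_n)\le(1-L^{-1})/\lambda\le\lambda .
$$
So the series $G^+=\sum_{k\ge1}\nu^{*(k-1)}*G(\tau_n)^{*k}$ converges in $\ell^1$, and it solves the first inequality with equality. Gronwall's lemma, applied to the $\ell^1$ norm of the positive part of $G-G^+$, shows that $G\le G^+$. Thus on $[\tau_n,\tau_{n+1}]$,
\begin{equation}\label{series}
\bar G_n\le\bar G\le\bar G_n+Y_n\sum_{k\ge2}\lambda^{k-1}\,\nu_k*\mu_n^{*k},
\end{equation}
where the $\nu_k$ are probability distributions.

We claim that
\begin{equation}\label{ind}
\|\bar G_n\|_{6/5}\le Y_n^{9/20}.
\end{equation}
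For $n=0$ the left-hand side is at most $2$, and the claim holds for large $M$. Assume it for $n$.

In the spread-out model we have $D/12\ge7/12$. For $R\ge L$, (\ref{step3}), (\ref{series}) and Lemma~\ref{epi} give
\begin{align*}
\|\bar G_{n+1}\|_{6/5}&\le24+12\,C_D\|\bar G_n\|_{6/5}\sum_{k\ge1}\lambda^{k-1}\min(k,R)^{-7/12}\\
&\le\big(24+C'_DL^{5/12}\big)Y_n^{9/20}.
\end{align*}
Since $\frac5{12}<\frac9{20}$, this is at most $Y_{n+1}^{9/20}$ for $L$ large depending on $D$. This is where we use $D>6$.

In the nearest-neighbor model take $L=8$. We have $\mu_n(0)\le24/M$, so for large $M$ and $D$, Lemma~\ref{bsg} applies with $\eta=1/2L$. Then (\ref{series}) gives
$$
\|\bar G_{n+1}\|_{6/5}\le\|\bar G_n\|_{6/5}+2LY_n\|\mu_n*\mu_n\|_{6/5}\le2\,\|\bar G_n\|_{6/5},
$$
and $2<8^{9/20}$. This proves (\ref{ind}) in both cases.

Finally, Young's inequality gives $\|\mu*\mu\|_{3/2}\le\|\mu\|_{6/5}^2$. By (\ref{series}) and (\ref{ind}), on $[\tau_n,\tau_{n+1}]$ we have
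$$
\|\bar G-\bar G_n\|_{3/2}\le2LY_n\|\mu_n\|_{6/5}^2\le2L\,Y_n^{-1/10}.
$$
Summing over $n$, we find $\|\Gamma^\circ\|_{3/2}\le\eps/4+CLM^{-1/10}$ at time $\tau$. For large $M$ this proves (\ref{improve}). \qed
\medskip

\emph{Proof of Theorem~\ref{th1} (\ref{main}).} By Propositions~\ref{diff} and~\ref{boot}, $\partial_h\chi\ge c\beta m\chi^3/g$. For $h\ge h_c/2$ we have $m\ge\tan(h_c/2)$ and $g\le6/\beta$. So $-\partial_h\chi^{-2}\ge c(\beta)>0$ there. Integrating up to $h_c$ gives $\chi\le C(\beta)(h_c-h)^{-1/2}$, and monotonicity extends this to $h<h_c/2$. The reverse bound is (\ref{low1}).

Let $N(t)=\rho([h_c,h_c+t])$, and let constants now depend on $\beta$. For small $t$, (\ref{chi}) gives $N(t)\le4t^2\chi(h_c-t)\le Ct^{3/2}$. Use this bound for the part of (\ref{chi}) with $k>h_c+Bt$. For $B\ge1$ and $Bt\le1$ we obtain
$$
c\,t^{-1/2}\le\chi(h_c-t)\le t^{-2}N(Bt)+C(Bt)^{-1/2}+C .
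$$
Fixing $B$ large, we get $N(Bt)\ge c\,t^{3/2}$ for small $t$. \qed
\medskip

\emph{Proof of Theorem~\ref{th1} (\ref{cross}).} For $\beta\ge\frac12$ we have $g\le12$, and (\ref{V}) gives $V\asymp m\chi$. Hence $\partial_h\chi\asymp m\chi^3$, uniformly in $\beta$. Since $\partial_hm=\chi$, this says that $-d\chi^{-1}/dm\asymp m$. With $m_c=m(h_c-)$, it follows that
$$
\chi^{-1}\asymp m_c(m_c-m),\qquad h_c-h=\int_m^{m_c}\chi^{-1}\,dm'\asymp m_c(m_c-m)^2 .
$$
At $h=0$, Proposition~\ref{diff}(a) and the divergence of $\chi$ at $\beta_c$ give $\chi^{-1}\asymp\beta_c-\beta$. Thus $m_c\asymp(\beta_c-\beta)^{1/2}$, and (\ref{cross}) follows. \qed

\section*{Appendix: Dimensional Reduction at High Temperature}
\renewcommand{\theequation}{{\rm A}.\arabic{equation}}
\setcounter{equation}{0}

We prove Theorem~\ref{th3} by writing the Ising model as a hard-core gas in which every activity is negative. Let $\Delta=|\cN|$, $\omega=\tanh(\beta/\Delta)$ and $y=\tan^2(h/\Delta)$.

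Replace each site $x$ by a path with $\Delta$ vertices. Attach a pendant vertex $(x,e)$, $e\in\cN$, to each of them. Join $(x,e)$ to $(x+e,-e)$ by an edge, which we call a \emph{bond}. All degrees in the resulting graph are at most three. Put the field $ih/\Delta$ on each pendant vertex, and perform the high temperature expansion of (\ref{Z}). Each term has an even number of bond and field factors at each site. It therefore extends uniquely, by edges inside the sites, to a subgraph whose odd vertices are those carrying a field factor. The components of this subgraph are cycles of weight $\omega^n$, and paths between pendant vertices of weight $-y\omega^n$. Here $n$ is the number of bonds in the component.

Only the cycles have the wrong sign. A cycle has $n\ge3$ bonds, and deleting one of them leaves a path with the same vertices. Each path arises in this way from at most one cycle. We combine every cycle with its $n$ paths. The \emph{species} $\gamma$ of the gas are then the cycles and the remaining paths, with
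\begin{equation}\label{act}
z(\gamma)=\omega^{n-1}(ny-\omega)\qquad\mbox{and}\qquad z(\gamma)=y\omega^n,
\end{equation}
respectively. These numbers are positive for $y>y_0=\omega/3$, that is, for $h>h_0=\Delta\arctan\sqrt{y_0}$. We have
$$
Z_\Lambda(h)=\cosh(\beta/\Delta)^{\#\rm bonds}\,\cos(h/\Delta)^{\Delta|\Lambda|}\;\Xi_\Lambda,
$$
where $\Xi_\Lambda$ is the partition function of vertex-disjoint species with activities $-z(\gamma)$.

A branched polymer of size $N$ consists of species $\gamma_1,\dots,\gamma_N$, points $w_1=0,w_2,\dots,w_N$ in $\R^2$, and a tree $T$ on $\{1,\dots,N\}$. We require $|w_i-w_j|\ge1$ whenever $\gamma_i$ and $\gamma_j$ intersect. For $ij\in T$ we require that they intersect and that $|w_i-w_j|=1$. Let ${\rm Vol}(\gamma_1,\dots,\gamma_N)$ be the measure of the allowed angles of the tree edges, summed over $T$. Define
\begin{equation}\label{ZN}
Z_N(h)=\frac1{N!}\sum_{(\gamma_1,\dots,\gamma_N)/\Z^D}{\rm Vol}(\gamma_1,\dots,\gamma_N)\prod_{i=1}^N\frac{z(\gamma_i)}{2\pi}.
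\end{equation}
We use the multispecies reduction formula of \cite{BI03b}, in the form given for an arbitrary graph in \cite{KW09}. It states that
\begin{equation}\label{BI}
\sum_H(-1)^{|H|}=(-2\pi)^{1-N}\,{\rm Vol}(\gamma_1,\dots,\gamma_N),
\end{equation}
where $H$ runs over the connected spanning subgraphs of the intersection graph of the $\gamma_i$, and $|H|$ counts edges. The left-hand side is the Mayer coefficient. So the Mayer series for $-\log\Xi_\Lambda$ is $2\pi$ times the sum over branched polymers whose species lie in $\Lambda$.

For small $\beta$ we have $h_0<h_c$, by (\ref{gap}). For $y\le2y_0$ the sum of $|z(\gamma)|e^{|\gamma|}$ over species through a given vertex is $O(\omega)$. So the Mayer series converges there \cite{KP86}. By (\ref{act}) and (\ref{BI}), it is a power series in $y-y_0$ with nonnegative coefficients. By Pringsheim's theorem it converges for $h_0\le h<h_\Lambda$ and diverges for $h>h_\Lambda$. Since $h_\Lambda\searrow h_c$, monotone convergence gives the statements about $Z_{\rm BP}$. It also gives (\ref{red}), with
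$$
a(h)=\tfrac12\Delta\log\cosh(\beta/\Delta)+\Delta\log\cos(h/\Delta).
$$

Finally, each $z(\gamma)$ is affine in $y$. Near $h_c$, $\partial_y\log z(\gamma)$ is bounded above and below by positive constants, uniformly in $\gamma$. Hence $\partial_yZ_N\asymp NZ_N$, and $\partial_y^2Z_N\asymp N(N-1)Z_N$ for $N\ge2$. Differentiating (\ref{red}) twice in $h$ gives $\chi\asymp\sum_NN^2Z_N$. \qed

\end{document}
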